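# THE LIMIT DISTRIBUTION OF THE LEAST SQUARES MODE ESTIMATOR IN UNIMODAL REGRESSION

Claude

*Autonomous unpublished manuscript*

The mode of the least squares fit of a unimodal regression function is shown to have a limit distribution. If the function falls off like $|x-x_0|^\alpha$ at its mode, the rate is $n^{1/(2\alpha+1)}$ and the limit depends only on $\alpha$, for a class of sub-Gaussian errors that includes the normal. Given the Brownian motion that describes the errors near the mode, the limit is still random: it is drawn from a diffuse measure of critical multiplicative chaos type. The proof determines the extremes of the residual sum of squares, viewed as a function of the candidate mode.

**1. Introduction.** Let $0\le x_1<\dots<x_n\le1$ be design points and let

$$y_i=f(x_i)+\sigma\varepsilon_i,\qquad i=1,\dots,n,$$

where $f$ is nondecreasing up to an unknown point $x_0$ and nonincreasing after it. The unimodal least squares estimator is

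$$\hat\theta=\arg\min\Big\{\sum_{i=1}^n(y_i-\theta_i)^2:\ \theta_1\le\dots\le\theta_j\ge\dots\ge\theta_n\text{ for some }j\Big\};$$

see [15, 22]. The mode is estimated by a design point $\hat x$ at which $\hat\theta$ is largest. This paper derives the limit distribution of $\hat x$.

For monotone functions, pointwise limit theory goes back to Prakasa Rao [21], Brunk [10] and Wright [25]. Anevski and Hössjer [3] gave it a general form, in which a continuous functional is applied to a rescaled drift plus rescaled noise, and a truncation argument removes the distant data. Under concavity, estimators of the mode also converge to functionals of Brownian motion; see [4] for log-concave densities and [12] for regression.

Less is known under unimodality alone. The closest earlier result is that of Shoung and Zhang [24], who proved that $\hat x$ converges almost surely at the optimal rate up to a logarithmic factor, for errors with exponential tails. Risk bounds for $\hat\theta$ are given in [6, 11], and Baraud [5] showed that $\hat\theta$ can be inconsistent under heteroscedasticity. To our knowledge no limit distribution has been obtained for $\hat x$, even for normal errors.

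The obstacle is the spike of a monotone fit at its endpoint. Each candidate mode gains a sum of squares of order $\log n$ from its own spike, with contributions from all scales down to single observations. The criterion that defines $\hat x$ therefore does not converge to a continuous process, and its differences are not determined by the Brownian limit of the errors.

Suppose that $f(x_0)-f(x)\sim\kappa|x-x_0|^\alpha$ and that the design has density $p$ at $x_0$. Our main result is that

$$\Big(\frac{\kappa^2pn}{\sigma^2}\Big)^{1/(2\alpha+1)}(\hat x-x_0)\xrightarrow{\mathcal L}\tau,\qquad P(\tau\in dt\mid B)=\frac{e^{\Phi(t)/3}Z(dt)}{\int e^{\Phi/3}\,dZ}.\tag{1}$$

Here $B$ is a two-sided Brownian motion, $\Phi$ is a continuous process determined by $B$ and $\alpha$, and $Z$ is a diffuse random measure built from the concave majorants of $B$. The law of $\tau$ has a density and does not depend on the error distribution.

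The proof uses methods developed for branching processes and the Gaussian free field: barriers, a change of measure and truncated second moments [2, 8, 9]. Poisson limits with a random intensity of this kind appear in [7]. The measure $Z$ is an analogue of the derivative measure of [14], and we identify it through its rooted measure, in the spirit of [23]. Our field is not Gaussian and has no exact branching structure. We use instead the Poisson description of concave majorants [1, 17] and a comparison obtained by deleting a block of observations. The passage from pure noise to regression follows the localization and truncation scheme of [3, 21].

The article is organized as follows. Section 2 treats the extremes of the criterion for pure noise. Section 3 proves (1), and Section 4 lists some remaining questions. The estimates used in Section 2 are proved in three appendices.

**2. Limit distributions.** Throughout, $\lambda=1/3$ and $v=6\sqrt3$. Positive constants $c,C$ may change from line to line and do not depend on $N$ or $n$.

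ASSUMPTION A1 (Errors). The variables $\varepsilon_i$, $i\in\mathbb Z$, are independent and identically distributed, with mean 0, variance 1 and a bounded density. For some $\gamma<3/2$ we have $Ee^{t\varepsilon_1}\le e^{\gamma t^2/2}$ for all real $t$.

Normal and uniform errors are examples. Let $S$ be the linearly interpolated two-sided walk with $S_0=0$ and $S_i-S_{i-1}=\varepsilon_i$. For real $N\to\infty$ put $B_N(t)=N^{-1/2}S_{Nt}$.

For a continuous path $w$, let $w(I)$ be its increment over the closed interval $I$, and define

$$D_t(b;w)=\sup_{I\ni t}\{w(I)-b|I|\}.$$

The *faces of $w$ at $t$* are the linear pieces of the least concave majorants of $u\mapsto w(t+u)-w(t)$ and $u\mapsto w(t)-w(t-u)$, $u\ge0$. We write $k$ for the length of a face and $s$ for its slope. Then $D_t(b;w)=\sum k(s-b)_+$, and the faces with $s>b$ make up the smallest maximizing interval.

Let $\mathcal W(\Theta)$ be the set of paths with $|w(u)|\le\Theta(1+|u|)^{3/4}$ for all $u$. Doob's inequality on dyadic intervals gives $P(B_N\in\mathcal W(\Theta))\to1$ as $\Theta\to\infty$, uniformly in $N$. If $w\in\mathcal W(\Theta)$, $b\ge1/2$ and $I$ meets $[-T,T]$, then

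$$w(I)\ge b|I|\quad\Longrightarrow\quad|I|\le C_{\Theta,T}/b.\tag{2}$$

Put $U=\lfloor\frac12\log N\rfloor$, $b_0=\infty$ and $b_m=e^{U-m}N^{-1/2}$ for $1\le m\le U$. Thus $e^{-m-1}<b_m\le e^{-m}$. A face of $S$ has *level* $m$ if $b_m<s\le b_{m-1}$. Summing over the faces of $S$ at an integer $j$, define

$$W_j(m)=\sum_{s>b_m}ks^2,\qquad\Gamma_j(m)=\sum k(s-b_m)_+^2=2\int_{b_m}^\infty D_j(b;S)\,db.$$

The field of interest, its centering and its point process are

$$\Gamma_j=\Gamma_j(U)=2\int_1^\infty D_{j/N}(b;B_N)\,db,\qquad\mu_N=vU-\tfrac92\log U,\qquad\Pi_N=\sum_{j\in\mathbb Z}\delta_{(j/N,\;\Gamma_j-\mu_N)}.$$

Point processes carry the vague topology on $\mathbb R\times(-\infty,\infty]$.

We next describe the limit. Let $\zeta=3\chi^2_M-v$, where the number $M$ of degrees of freedom is Poisson with mean $2\sqrt3$. Then $E\zeta=0$. For $a\ge0$, let $h(a)$ be the expected position of a random walk with steps $\zeta$, started at 0, at the first time it exceeds $a$. The function $h$ is positive and nondecreasing. It is continuous, because the walk has no atoms in $[0,\infty)$ at positive times.

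Summing over the faces of $B$ at $t$, put $X_r(t)=\sum_{1<s\le e^r}ks^2-vr$. For positive integers $A$ and $R$, define

$$Z_R^A(dt)=h(A-X_R(t))\,\mathbb 1\Big\{\max_{r\le R}X_r(t)\le A\Big\}\exp\Big(\lambda\sum_{1<s\le e^R}k(s-1)^2-2(\sqrt3-1)R\Big)\,dt,\tag{3}$$

where $r$ runs over integers. A *test function* is a bounded $F(w,t)$ which, for some $T$, vanishes for $|t|\ge T$ and is Lipschitz with respect to $|t-t'|+\sup_{[-T,T]}|w-w'|$.

THEOREM 1. (i) *For every sufficiently large $A$ there is a unique $B$-measurable random measure $Z^A$ such that, for all test functions,*

$$E\int F(B,t)\,Z^A(dt)=\lim_{R\to\infty}E\int F(B,t)\,Z_R^A(dt).$$

*The $Z^A$ increase to a measure $Z$ which is a.s. locally finite, has no atoms and charges every open interval. Each fixed Lebesgue null set is a.s. a null set of $Z$.*

(ii) *Suppose Assumption A1 holds. Every sequence $N\to\infty$ has a subsequence along which $(B_N,\Pi_N)\xrightarrow{\mathcal L}(B,\Pi)$, with the following property. Let $\eta$ be obtained from $\Pi$ by keeping only the highest point above each $t$. For some constant $c_*\in(0,\infty)$, and conditionally on $B$, the process $\eta$ is Poisson with intensity $c_*Z(dt)e^{-\lambda x}dx$.*

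The proof rests on two propositions, established in Appendices B and C.

PROPOSITION 1. *Suppose Assumption A1 holds and $N$ is large.*

(i) *For $A\ge1$, $P(\max_{0\le j\le N}\Gamma_j>\mu_N+A)\le CA^3e^{-\lambda A}$.*

(ii) *For each $K$, the number of $j\in[0,N]$ with $\Gamma_j\ge\mu_N-K$ is tight. The probability that two such points are at a distance in $[N^{1/10},\delta N]$ tends to zero as $N\to\infty$ and then $\delta\to0$.*

(iii) *There are $K$ and $c>0$ such that $P(\max_{0\le j\le N}\Gamma_j\ge\mu_N-K)\ge c$.*

Let $U_1=\lceil U/2\rceil$ and $U_2=U-U_1$. Call $j$ a *peak* if it is the leftmost maximizer of $\Gamma_{j'}(U_1)$ over $|j'-j|\le N^{1/10}$. Put $X_{j,r}=W_j(U)-W_j(U-r)-vr$, and consider the events

$$\mathcal F_j^A=\{W_j(m)-vm\ge-A\text{ for }m\le U_1\},\qquad\mathcal C_j^A=\{X_{j,r}\le A\text{ for }r\le U_2\}.$$

Let $\eta_N$ be the part of $\Pi_N$ that comes from peaks. Let $\eta_N^A$ be the part that comes from peaks for which $\mathcal F_j^A\cap\mathcal C_j^A$ holds.

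PROPOSITION 2. *Suppose Assumption A1 holds.*

(i) *For fixed $T$ and $K$, the probability that $\eta_N^A\ne\eta_N$ on $[-T,T]\times[-K,\infty)$ tends to zero as $N\to\infty$ and then $A\to\infty$.*

(ii) *There are numbers $c_N^A\in[0,C_A]$, nondecreasing in $A$, with the following property. For every test function $F$ and every continuous $\chi\ge0$ of compact support, the variables $J_N=\int F(B_N,t)\chi(x)\,\eta_N^A(dt,dx)$ are uniformly integrable, and*

$$\lim_{R\to\infty}\limsup_{N\to\infty}\Big|EJ_N-c_N^A\int\chi(x)e^{-\lambda x}dx\;E\int F(B,t)\,Z_R^A(dt)\Big|=0.$$

PROOF OF THEOREM 1. By Proposition 1 and stationarity, $\Pi_N$ is tight and loses no mass at $x=\infty$. Choose a subsequence along which

$$(B_N,\Pi_N,\eta_N,\eta_N^1,\eta_N^2,\dots)\xrightarrow{\mathcal L}(B,\Pi,\eta',\eta^1,\eta^2,\dots)$$

and $c_N^A\to c^A$ for every $A$. Proposition 2(i) gives $\eta^A\uparrow\eta'$.

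*Step 1: $\eta'=\eta$.* An interval containing $j$ can be extended to contain $j'$. Hence $|D_j(b;S)-D_{j'}(b;S)|\le\sum(|\varepsilon_i|+b)$, where the sum is over the steps between $j$ and $j'$. Since $b_{U_1}\le CN^{-1/4}$, it follows that

$$\Gamma_j-\Gamma_{j'}=\Gamma_j(U_1)-\Gamma_{j'}(U_1)+o_P(1),$$

uniformly over $|j|\le TN$ and $|j-j'|\le N^{1/10}$.

By Proposition 1(ii), with probability close to one the points of $\Pi_N$ in $[-T,T]\times[-K,\infty)$ form clusters. In the index $j$, these have diameter less than $N^{1/10}$ and are more than $\delta N$ apart. Consider a cluster, away from $\pm T$, whose top exceeds $-K+1$. It contains exactly one peak, namely its leftmost maximizer of $\Gamma_j(U_1)$, and the height of this peak is within $o_P(1)$ of the top. Since $T$ and $K$ are arbitrary, $\eta'=\eta$.

*Step 2: Every open interval $I$ has $\eta(I\times\mathbb R)>0$ a.s.* Apply Proposition 1(iii) with $N'=\theta N$ in place of $N$, where $0<\theta<1$. By (2), the bound remains true, with $c/2$ in place of $c$, if only intervals inside a window of length $CN'$ are allowed in the definition of $D_j$. This restriction decreases the field, as does the replacement of $N$ by $N'$.

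Given $\ell$, choose $\theta$ so that $\ell$ disjoint windows fit into $NI'$, where $I'\subset I$ is compact. The windows are independent, and $\mu_N-\mu_{N'}$ is bounded. Thus $P(\eta(I\times\mathbb R)=0)\le(1-c/2)^\ell$ for every $\ell$.

*Step 3: The conditional mean.* If $c^A=0$, Proposition 2(ii) gives $\eta^A=0$. So Step 2 shows that $c^A>0$ for large $A$. For such $A$, the same proposition shows that the limit in part (i) of the theorem exists and that

$$E\int F(B,t)\chi(x)\,\eta^A(dt,dx)=c^A\int\chi(x)e^{-\lambda x}dx\ \lim_{R\to\infty}E\int F(B,t)\,Z_R^A(dt).$$

Test functions determine measures on the space of pairs $(w,t)$. Therefore

$$E(\eta^A\mid B)=c^AZ^A(dt)e^{-\lambda x}dx,$$

with $Z^A$ as in (i), and $Z^A$ is unique. It increases with $A$ because $Z_R^A$ does. By stationarity, $EZ^A$ is a multiple of Lebesgue measure, which gives the assertion on null sets. Letting $A\to\infty$, we obtain $E(\eta\mid B)=c_*Z(dt)e^{-\lambda x}dx$ with $c_*=\lim c^A\in(0,\infty]$.

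The process $\eta$ has at most one point above each $t$, whereas $\int_{\mathbb R}e^{-\lambda x}dx=\infty$. Consequently $Z$ has no atoms, and given $B$ the process $\eta$ has no fixed locations.

*Step 4: Conditional independence.* Let $I_1,\dots,I_\ell$ be bounded open intervals with disjoint closures. Define $\Pi_N^{(i)}$ on $I_i\times\mathbb R$ like $\Pi_N$, but allow only intervals inside $\bar I_i$ in the definition of $D_t(b;B_N)$. Call the restricted functional $D_t^{(i)}$. The heights in $\Pi_N$ and $\Pi_N^{(i)}$ differ by

$$\varphi_i(t;B_N)=2\int_1^\infty\big(D_t-D_t^{(i)}\big)(b;B_N)\,db.$$

By (2), the integrand vanishes for large $b$, uniformly over $\mathcal W(\Theta)$ and over $t$ in compact subsets of $I_i$. So $\varphi_i$ is jointly continuous on these sets. Hence $\Pi_N^{(i)}$ converges, jointly with $(B_N,\Pi_N)$, to the process $\Pi^{(i)}$ obtained by lowering the points of $\Pi$ above $I_i$ by $\varphi_i(t;B)$.

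The pairs consisting of $\Pi_N^{(i)}$ and the increments of $B_N$ on $I_i$ are independent of each other. They are also independent of the increments of $B_N$ at a positive distance from the $I_i$. This passes to the limit, so the $\Pi^{(i)}$ are conditionally independent given $B$. As $\varphi_i(\cdot;B)$ is determined by $B$, the restrictions of $\eta$ to the $I_i$ are conditionally independent too. Since there are no fixed locations, the same holds for adjacent intervals.

*Step 5: Conclusion.* A marked point process on $\mathbb R$ with at most one point at each location, independent increments and no fixed locations is Poisson ([19], Chapter 12). We apply this, given $B$, to the restriction of $\eta$ to $x>-K$, for each $K$. Step 2 shows that $Z$ charges every open interval. A locally finite Poisson process has a locally finite intensity, so $c_*<\infty$ and $Z$ is locally finite. □

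COROLLARY 1. *Under Assumption A1 there are constants $\mu_N^*=3\sqrt3\log N-\frac92\log\log N+O(1)$ such that*

$$P\Big(\max_{0\le j\le N}\Gamma_j\le\mu_N^*+x\Big)\to E\exp\big(-Z([0,1])e^{-x/3}\big),\qquad x\in\mathbb R.$$

PROOF. Along a subsequence as in Theorem 1, the distribution function of $\max_j\Gamma_j-\mu_N$ tends to $E\exp(-3c_*Z([0,1])e^{-x/3})$, which is continuous and strictly increasing. Let $\mu_N^*$ be the quantile of $\max_j\Gamma_j$ of order $Ee^{-Z([0,1])}$. Then $\mu_N^*-\mu_N\to3\log(3c_*)$ along the subsequence, and the result follows. □

**3. Regression.** We return to the model of Section 1, with $\sigma>0$. The design is deterministic, with empirical distribution function $F_n$.

ASSUMPTION A2 (Regression function). The function $f:[0,1]\to\mathbb R$ is nondecreasing on $[0,x_0]$ and nonincreasing on $[x_0,1]$, where $0<x_0<1$. For some $\kappa,\alpha>0$ we have $f(x_0)-f(x)\sim\kappa|x-x_0|^\alpha$ as $x\to x_0$.

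ASSUMPTION A3 (Design). There is a $p>0$ such that $F_n(x_0+u_n)-F_n(x_0)\sim pu_n$ whenever $u_n\to0$ and $\liminf n^{1/(2\alpha+1)}|u_n|>0$.

Assumption A3 holds for $x_i=i/n$. By Bernstein's inequality and the Borel–Cantelli lemma, it also holds a.s. for an i.i.d. design whose density is continuous and positive at $x_0$. Such a design, if independent of the errors, is covered by conditioning.

Put

$$\delta_n=\Big(\frac{\sigma^2}{\kappa^2pn}\Big)^{1/(2\alpha+1)},\qquad N=np\,\delta_n,\qquad j_0=nF_n(x_0).$$

Shift all indices by $j_0$, so that $x_i\le x_0$ exactly for the design points with $i\le0$. (The symbol $x_0$ continues to denote the mode, and a design point with shifted index $i$ is written $x_{[i]}$.) Let

$$H(t)=B(t)-\frac{\operatorname{sgn}(t)|t|^{\alpha+1}}{\alpha+1},$$

and for $K>|t|^\alpha+1$ define

$$\Phi^K(t)=2\int_{-\infty}^{K-|t|^\alpha}\big(D_t(b;H)-\mathbb 1_{\{b<0\}}D_0(b;H)\big)\,db-2\int_1^KD_t(b;B)\,db.\tag{4}$$

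THEOREM 2. *Suppose Assumptions A1, A2 and A3 hold. Almost surely, $\Phi^K$ converges locally uniformly to a continuous function $\Phi$ as $K\to\infty$, and $0<\int e^{\Phi/3}dZ<\infty$. For any measurable choice of $\hat x$,*

$$\big(B_N,\ \delta_n^{-1}(\hat x-x_0)\big)\xrightarrow{\mathcal L}(B,\tau),\qquad P(\tau\in dt\mid B)=\frac{e^{\Phi(t)/3}Z(dt)}{\int e^{\Phi/3}\,dZ}.$$

*The law of $\tau$ depends only on $\alpha$, is absolutely continuous and has support $\mathbb R$.*

NOTE 1. If $f''(x_0)<0$ and $x_i=i/n$, the normalization is $\delta_n^{-1}=(nf''(x_0)^2/(4\sigma^2))^{1/5}$.

NOTE 2. The conditional law of $\tau$ given $B$ has no atoms. In the limit, $\hat x$ therefore behaves as a randomized estimator based on the path $H$.

PROOF. *Step 1: Rescaling.* Let $g_n(u)=\sqrt N(f(x_{[i]})-f(x_0))/\sigma$ for $u\in((i-1)/N,i/N]$. On $\mathcal D_n=[-j_0/N,(n-j_0)/N]$ put

$$H_n(t)=B_N(t)+\int_0^tg_n(u)\,du.$$

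This is the rescaled partial sum process of $(y_i-f(x_0))/\sigma$. In $D_t(b;H_n)$ only subintervals of $\mathcal D_n$ are allowed.

The function $g_n$ is nonpositive, nondecreasing on the negative axis and nonincreasing on the positive axis. The assumptions give $(x_{[\lceil Nt\rceil]}-x_0)/\delta_n\to t$ and $g_n(t)\to-|t|^\alpha$, locally uniformly. For large $n$ they also give

$$c_1|u|^\alpha\le-g_n(u)\le C_1|u|^\alpha,\qquad u\in\mathcal D_n,\ |u|\ge1.\tag{5}$$

Indeed, along sequences with $N|u|/n\to0$ the ratio $-g_n(u)/|u|^\alpha$ tends to one. Along sequences with $N|u|/n\ge c$, both $-g_n(u)$ and $|u|^\alpha$ are of order $\sqrt N$. Finally, $j_0/n$ is bounded away from 0 and 1. So there is a $c_0\in(0,1]$ such that $[-c_0|t|,c_0|t|]\subset\mathcal D_n$ whenever $t\in\mathcal D_n$.

*Step 2: The criterion.* For a split point $j$, fit a nondecreasing sequence to the data with $i\le j$ and a nonincreasing sequence to the rest. Every such fit is unimodal. If $\hat\theta$ is largest at $j$, then $j$ is therefore an optimal split.

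The fitted values are the slopes of the faces at $j$ [22]. So the optimal splits maximize $\sum ks^2$, taken over all faces of $H_n$ at $t=j/N$. Now

$$s^2=2\int_0^\infty(s-b)_+\,db+2\int_{-\infty}^0(b-s)_+\,db,\qquad\sum k(b-s)_+=D_t(b;H_n)-\sum k(s-b),$$

and the last sum does not depend on $t$. Hence the optimal splits maximize

$$G_n(t)=2\int_{-\infty}^\infty\big(D_t(b;H_n)-\mathbb 1_{\{b<0\}}D_0(b;H_n)\big)\,db$$

over the grid $t=j/N$.

*Step 3: Local convergence.* Fix $T$, and suppose that $B_N\to B$ locally uniformly within one set $\mathcal W(\Theta)$. We claim that

$$\sup_{|j|\le TN}|G_n(j/N)-\Gamma_j-\Phi(j/N)|\to0.\tag{6}$$

Let $\Phi_n^K$ be (4) with $H_n,B_N$ in place of $H,B$. There is a $K_1$ such that, for $b\le-K_1$ and $|t|\le T$, the maximizing intervals contain $[-T,T]$. Then $D_t=D_0$. For $b\ge-K_1$, the maximizing intervals lie in a fixed compact set, by (5). Thus $\Phi^K$ is continuous, and $\Phi_n^K\to\Phi^K$ uniformly on $[-T,T]$.

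The remainder at $t=j/N$ is

$$G_n(t)-\Gamma_j-\Phi_n^K(t)=2\int_K^\infty\big(D_t(b-|t|^\alpha;H_n)-D_t(b;B_N)\big)\,db.$$

For large $K$, all the maximizing intervals involved have length at most $C/K$, by (2) and $g_n\le0$. Let $\omega$ be the supremum of $|g_n(u)+|t|^\alpha|$ over $|t|\le T$ and $|u-t|\le C/K$. Then

$$D_t(b+\omega;B_N)\le D_t(b-|t|^\alpha;H_n)\le D_t(b-\omega;B_N),\qquad b\ge K.$$

So the remainder is at most $2\omega D_t(1;B_N)\le C\omega$ in absolute value, and $\omega\to0$ as $n\to\infty$ and then $K\to\infty$. The same bounds, applied to $H$ and $B$, show that $\Phi^K$ is uniformly Cauchy on $[-T,T]$. This proves (6).

*Step 4: Truncation.* We show that, for $B_N\in\mathcal W(\Theta)$, large $n$ and $|t|=|j|/N\ge T(\Theta)$,

$$G_n(t)\le\Gamma_j-c|t|^{2\alpha+1}.\tag{7}$$

Take $t>0$; the other case is symmetric. The range $b\ge1$ contributes at most $\Gamma_j$ to $G_n(t)$, since $g_n\le0$.

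Next let $b\le-2C_1t^\alpha$. Take an interval that contains $t$ but not 0, and extend it to the left as far as $-c_0t$. This increases $H_n(I)-b|I|$ by at least $c_0C_1t^{\alpha+1}-C_\Theta t^{3/4}>0$. So $D_t\le D_0$, and this range contributes a nonpositive amount.

Finally let $-2C_1t^\alpha<b<1$, and write $D^\circ$ for the functional of the noiseless path $\int_0^{\cdot}g_n$. The maximizing intervals for $D_t,D_0,D_t^\circ,D_0^\circ$ lie in $[-Ct,Ct]$. Otherwise, by (5), moving a distant endpoint $u$ to $u/2$ would gain at least $c|u|^{\alpha+1}-C_\Theta|u|^{3/4}>0$. Hence $|D-D^\circ|\le C_\Theta t^{3/4}$. Also,

$$D_t^\circ(b)\le\int(g_n-b)_+=D_0^\circ(b),$$

and the right side is zero for $b\ge0$.

Choose $c_2>0$ small and let $b\in[-2c_2t^\alpha,-c_2t^\alpha]$. Then $D_0^\circ(b)\ge ct^{\alpha+1}$ by (5), and $g_n-b\le-ct^\alpha$ on $[t/2,\infty)$. An interval containing $t$ either lies in $[t/2,\infty)$ or contains $[t/2,t]$. Both cases give $D_t^\circ(b)\le D_0^\circ(b)-ct^{\alpha+1}$. Altogether this range contributes at most $C_\Theta t^{\alpha+3/4}-ct^{2\alpha+1}$, which proves (7).

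Apply Proposition 1(i) on each unit interval of $t$, and sum. Together with (7), this gives, for every $K$,

$$\lim_{T\to\infty}\limsup_{n\to\infty}P\Big(\max_{|j|>TN}G_n(j/N)\ge\mu_N-K\Big)=0.\tag{8}$$

*Step 5: Conclusion.* Take a subsequence as in Theorem 1. Use a Skorokhod representation that includes the smallest $\Theta$ with $B_N\in\mathcal W(\Theta)$, which is tight. By (6), the points $(j/N,G_n(j/N)-\mu_N)$ converge, jointly with $B_N$, to the points of $\Pi$ raised by $\Phi(t)$.

Given $B$, the correspondingly raised version of $\eta$ is Poisson with intensity $c_*e^{\lambda\Phi(t)}Z(dt)e^{-\lambda x}dx$. By (8), it has finitely many points above any level, so $\int e^{\lambda\Phi}dZ<\infty$. This integral is positive by Theorem 1. The process therefore has a unique highest point, whose location $\tau$ has the stated conditional law.

By (8), every maximizer of $G_n$ converges in law to $\tau$, jointly with $B_N$. The limit does not involve $c_*$, so the whole sequence converges. Step 1 transfers the result to $\hat x$. The properties of the law of $\tau$ follow from Theorem 1(i). □

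**4. Concluding remarks.** Theorem 1 characterizes $Z^A$ by convergence against test functions. We have not shown that $Z_R^A$ converges in probability, nor that $c_*$ is the same along all subsequences. Neither fact is needed for Theorem 2.

The bound $\gamma<3/2$ gives $S_k^2/k$ an exponential moment of order greater than $\lambda=1/3$, uniformly in $k$. For errors with $Ee^{\varepsilon_1^2/3}=\infty$, or for dependent errors, the present argument does not apply. It would also be useful to tabulate the quantiles of $\tau$.

## APPENDIX A: THE FIELD AT ONE POINT

We fix $j$ and drop it from the notation. Let $\xi_m=W(m)-W(m-1)$ and $\Delta(m)=W(m)-\Gamma(m)$. A face of level $i\le m$ contributes $k(2sb_m-b_m^2)$ to $\Delta(m)$, so

$$0\le\Delta(m)\le\sum_{i\le m}(1\wedge2e^{i-m})\,\xi_i.\tag{9}$$

Let $I(m)$ be the interval made up of the faces of level at most $m$. The steps in $I(m)$, together with the position of $j$ in it, form the *inner part* of level $m$. The sequences of steps to the left and right of $I(m)$ form the *outer part*.

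These two parts are independent. Indeed, the event that $S_{j+i}-b_mi$, $i\ge0$, is maximal at $i=l$ is the intersection of a condition on the first $l$ steps and a condition, not depending on $l$, on the later steps. The same holds on the left. The inner part determines the faces of level at most $m$, and the outer part determines the others.

By Abramson and Pitman ([1], Section 5.1), the faces on each side of $j$ form a Poisson process with intensity $k^{-1}P(S_k/k\in ds)$, for $k\ge1$ and $s>0$. So the $\xi_m$ are independent compound Poisson variables. Call their Lévy measures $\nu_m$. Let $\nu$ be twice the $\chi_1^2$ law, and fix $\lambda'\in(\lambda,1/(2\gamma))$.

LEMMA A.1. *We have $\int e^{\lambda'x}|\nu_m-\nu|(dx)\le Ce^{-cm}$ for $1\le m\le U$.*

PROOF. Assumption A1 gives $E\exp(tS_k^2/k)\le(1-2t\gamma)^{-1/2}$ for $0<t<1/(2\gamma)$. For $m=1$, the claim follows from this bound, Hölder's inequality and $P(S_k>kb_1)\le e^{-ck}$.

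Let $m\ge2$. Let $p_k$ be the density of $S_k/\sqrt k$, and $\phi$ the standard normal density. Under the map $z\mapsto z^2$, $z>0$, the measure $\nu$ is the image of $4\phi(z)\,dz$, and $\nu_m$ is the image of

$$2\sum_kk^{-1}p_k(z)\,\mathbb 1\{z^2/b_{m-1}^2\le k<z^2/b_m^2\}\,dz.$$

The sum of $k^{-1}$ over this range of $k$ is $2+O(1\wedge b_m^2/z^2)$. The error term contributes $O(b_m)$ after integration against $e^{\lambda'z^2}\phi(z)$. It remains to bound

$$\sum_kk^{-1}\int_0^{b_{m-1}\sqrt k}e^{\lambda'z^2}|p_k(z)-\phi(z)|\,dz.$$

For $k\le e^{m/2}$ use $p_k\le C\sqrt k$. These terms total at most $Ce^{-m/2}$.

For larger $k$ use $\sup|p_k-\phi|\le Ck^{-1/2}$, which holds for bounded densities with a third moment ([20], Chapter VII). Split the integral at $z^2=\delta\log k$, with $\delta$ small, and use the exponential moment bound on the tail. The integral is then at most $Ck^{-c}$, and summation completes the proof. □

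Let $Q$ be the probability measure with density proportional to $e^{\lambda W(U)}$. Inner and outer parts remain independent under $Q$, and the intensity of the faces of level at most $U$ is multiplied by $e^{\lambda ks^2}$. The measure $e^{\lambda x}\nu(dx)$ is $2\sqrt3$ times the law of $3\chi_1^2$.

Under $Q$, therefore, the variables $\xi_m-v\ge-v$ are independent and have uniformly bounded exponential moments of order $\lambda'-\lambda$. Their means are $O(e^{-cm})$, and their laws are within $Ce^{-cm}$ of that of $\zeta$ in total variation. Also

$$\log Ee^{\lambda\xi_m}=2(\sqrt3-1)+O(e^{-cm})=\lambda v-2+O(e^{-cm}).\tag{10}$$

Put $Y_m=W(m)-m\mu_N/U$. For a *block* of levels $m+1,\dots,m+\ell$, write $Y_i'=Y_{m+i}-Y_m$ and $\psi_\ell(i)=(i\wedge(\ell-i))^{1/20}$. By (10), every event $E$ determined by $\xi_{m+1},\dots,\xi_{m+\ell}$ satisfies

$$P(E)\asymp e^{-2\ell}U^{3\ell/(2U)}E_Q(e^{-\lambda Y_\ell'};E).\tag{11}$$

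We often use that

$$i\,(\log U)/U\le C+\log i,\qquad1\le i\le U.\tag{12}$$

We also use Harris's inequality [18], by which increasing functions of independent variables are nonnegatively correlated. The argument for part (a) below is of the kind used for moving boundaries in [13].

LEMMA A.2. *Let $a\ge1$.*

(a) *Let $T_i$, $i\le\ell$, be the partial sums of $\ell$ distinct variables $\xi_m-v$ in any order, or of independent copies of $\zeta$, or the negatives of such sums. Then*

$$Q(T_i\ge-a-i^{1/10}\text{ for }i\le\ell)\le Ca\ell^{-1/2},\qquad\sup_xQ(T_\ell\in[x,x+1])\le C\ell^{-1/2}.$$

(b) *For every block and every real $y$,*

$$Q(Y_i'\ge-a-\psi_\ell(i)\text{ for }i\le\ell,\ Y_\ell'\le a)\le Ca^3\ell^{-3/2},\tag{13}$$

$$P(Y_i'\ge-a-\psi_\ell(i)\text{ for }i\le\ell,\ Y_\ell'\ge y)\le C(a+|y|)^3e^{-2\ell-\lambda y}.\tag{14}$$

(c) *Let $V_m=A+W(m)-vm$ and $E_\ell=\{V_m\ge0\text{ for }m\le\ell\}$. For $K\ge1$ and $\ell\ge K^2$,*

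$$Q(E_\ell,\ V_\ell\notin[\sqrt\ell/K,K\sqrt\ell])\le C_A/(K\sqrt\ell).$$

*If $A$ is large, and $K$ is large depending on $A$, then $Q(E_\ell,\ V_\ell\in[\sqrt\ell/K,K\sqrt\ell])\ge1/(2K\sqrt\ell)$.*

PROOF. (a) All but a bounded number of the steps are close in total variation to $\pm\zeta$. So the second bound is the Kolmogorov–Rogozin inequality ([20], Chapter III).

For the first bound we may center the steps, since their means are summable. Let $\theta$ be the first $i$ with $T_i<-a-i^{1/10}$, and put $q_i=Q(\theta>i)$. Optional stopping gives $E_Q(T_\ell;\theta>\ell)=-E_Q(T_\theta;\theta\le\ell)$. Moreover

$$-T_\theta\le a+2\theta^{1/10}+\sum_i\big(|T_i-T_{i-1}|-i^{1/10}\big)_+,$$

and the last sum has bounded mean. Hence

$$E_Q((T_\ell)_+;\theta>\ell)\le Ca+2E_Q(\theta\wedge\ell)^{1/10}\le Ca+C\sum_{1\le i<\ell}i^{-9/10}q_i.$$

By Harris's inequality, the left side is at least $q_\ell E_Q(T_\ell)_+$, which is at least $c\sqrt\ell\,q_\ell$ for large $\ell$. Thus $u_\ell=\sqrt\ell\,q_\ell$ satisfies $u_\ell\le Ca+C\sum_{i<\ell}i^{-7/5}u_i$. Gronwall's lemma gives $u_\ell\le Ca$.

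(b) By (12), the extra drift in $Y'$ can be absorbed in the boundary of part (a). Apply the first bound of (a) to the first third of the block, and to the last third with time and sign reversed. Given these two thirds, the sum over the middle third must fall in an interval of length $2a$. This gives (13).

For (14), use (11) and (12). Then apply (13) on each event $Y_\ell'\in[y+i,y+i+1]$, $i\ge0$, with $a+|y|+i+1$ in place of $a$.

(c) Let $\theta$ be the first time at which $V$ is negative. Then $V_\theta\in[-v,0)$, so optional stopping gives $E_Q(V_\ell;E_\ell)=A+O(1)$. It also gives

$$E_Q(V_\ell^2;E_\ell)\le C_A+C\sum_{m<\ell}Q(E_m)\le C_A\sqrt\ell.$$

Markov's inequality bounds the probability of $E_\ell\cap\{V_\ell>K\sqrt\ell\}$. The two bounds in (a), each applied to half of the steps, bound that of $E_\ell\cap\{V_\ell<\sqrt\ell/K\}$.

Each of these two events contributes at most $C_A/K$ to $E_Q(V_\ell;E_\ell)$. For large $A$ and $K$, the middle range therefore contributes at least $1/2$, which gives the lower bound. □

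## APPENDIX B: BOUNDS OVER ALL POINTS

Write $\psi=\psi_U$ and $D_j(b)=D_j(b;S)$. Note that $|\psi(m)-\psi(m')|\le|m-m'|^{1/20}$.

LEMMA B.1. *Let $A\ge1$. Outside an event of probability at most $CA^3e^{-\lambda A}$, all $j\in[0,N]$ and $0\le m\le U$ satisfy*

$$\Gamma_j(U)-\Gamma_j(m)\le(U-m)\mu_N/U+A+\psi(m).$$

PROOF. Fix $m<U$ and put $\ell=U-m$. Cover the integers in $[0,N]$ by at most $Ce^{2\ell}$ sets $J$, each consisting of at most $e^{2m}$ consecutive integers.

Fix $J$ and delete the steps between its endpoints. The remaining sequence has the original law and is independent of the deleted steps. Mark with a tilde its quantities at the point where $J$ was. Let $O$ be the largest increment of $S$ over a subinterval of $J$. Then $D_j(b)\le\tilde D(b)+O$ for every $j\in J$. Hence

$$\Gamma_j(m+i)-\Gamma_j(m)\le\tilde W(m+i)-\tilde W(m)+\rho,\qquad\rho=\tilde\Delta(m)+2b_mO,$$

where $\rho=0$ if $m=0$.

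The variable $\rho$ is independent of $\tilde\xi_{m+1},\dots,\tilde\xi_U$, and $Ee^{\lambda'\rho}\le C$. To see the latter, note that $b_mO$ has a Gaussian tail. Also (9), convexity and Lemma A.1 give $\log Ee^{\lambda'\tilde\Delta(m)}\le C\sum_{i\le m}e^{i-m}$.

Suppose that $m$ is the largest index at which some given $j\in J$ violates the asserted inequality. Subtracting the inequalities at $m$ and at $m+i$, we obtain

$$\tilde Y_i'\ge-\rho-\psi_\ell(i)\quad(i\le\ell),\qquad\tilde Y_\ell'\ge A+\psi(m)-\rho.$$

Condition on $\rho$ and apply (14). This event has probability at most $C(A+\psi(m))^3e^{-2\ell-\lambda(A+\psi(m))}$. Now sum over $J$ and $m$. □

Call $j$ *$A$-high* if $Y_m\ge-A-\psi(m)$ for all $m\le U$. Call it *$L$-good* if, for all $m\le U$,

$$Y_m\ge5\psi(m)-L\qquad\text{and}\qquad\xi_m\le L+\psi(m).$$

A good point is $L$-high. By (14),

$$P(j\text{ is }A\text{-high})\le CA^3e^{\lambda A}/N.\tag{15}$$

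The faces of level $i$ have total length at most $\xi_i/b_i^2$ and total increment at most $\xi_i/b_i$. Together with (9), this shows that an $L$-good point satisfies, for $m\ge1$,

$$|I(m)|\le C(L+\psi(m))e^{2m},\qquad D_j(b_m)\le C(L+\psi(m))e^m,\qquad\Delta(m)\le4\psi(m)+C_L.\tag{16}$$

In particular, for all $m\le U$,

$$\Gamma_j(m)\ge m\mu_N/U+\psi(m)-C_L.\tag{17}$$

LEMMA B.2. *For fixed $A\ge1$, we have $\sup_NN\,P(j\text{ is }A\text{-high but not }L\text{-good})\to0$ as $L\to\infty$.*

PROOF. Call the event $E$. By (11), it suffices to show that $Q(E,Y_U\le a)\le a^6U^{-3/2}o(1)$ as $L\to\infty$, uniformly in $a\ge A$ and $N$. Write $\bar m=m\wedge(U-m)$.

Suppose that $Y_m<5\psi(m)-L$. This is possible for a high point only if $\psi(m)>(L-A)/6$. Apply (13) to the blocks below and above $m$, with parameter $C(a+\psi(m))$. The probability is at most

$$C(a+\psi(m))^6m^{-3/2}(U-m)^{-3/2}\le Ca^6\bar m^{-6/5}U^{-3/2}.$$

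The sum over the possible $m$ is $a^6U^{-3/2}o(1)$.

Suppose instead that $\xi_m>L+\psi(m)$. If $m\le U/2$, condition on $\xi_1,\dots,\xi_m$ and apply (13) to the remaining block, with parameter $C(a+\psi(m)+|Y_m|)$. If $m>U/2$, condition on $\xi_m,\dots,\xi_U$ and use the parameter $C(a+\psi(m)+|Y_U-Y_{m-1}|)$. By the Cauchy–Schwarz inequality, the probability is at most

$$Ca^3(1+\bar m)^3e^{-c(L+\psi(m))}U^{-3/2}.$$

The sum over $m$ is again of the required order. □

LEMMA B.3. *If $0\le m\le U$ and $|j-j'|\ge e^{2m}$, then*

$$P(j\text{ and }j'\text{ are }L\text{-good})\le C_LN^{-1}e^{-2m-\lambda\psi(m)/2}.$$

PROOF. By reversal we may take $j<j'$. Put $q=\lceil q_0+\log(1+\psi(m))\rceil$, where $q_0$ is large depending on $L$. If $m\le3q$, then $m\le C_L$, and (15) suffices.

Otherwise, let $J$ be the interval with center $j'$ and radius $d=\lfloor e^{2(m-2q)}\rfloor$. If both points are good, (16) shows that $I_j(m-q)$ is disjoint from $J$ and that $I_{j'}(m-3q)\subset J$. Define

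$$O=\max_{i\in J}(S_i-S_{j'-d}),\qquad O^-=\max_{j'-d\le i\le j'}(S_i-S_{j'}).$$

Then $O\le D_{j'}(b)+2db+O^-$ for every $b>0$. Taking $b=b_{m-2q}$ and using (16), we obtain

$$b_{m-q}O\le C_L+e^{2q-m}O^-.\tag{18}$$

Delete the steps in $J$, and mark with a tilde the quantities at $j$ in the new sequence. An interval containing $j$ meets $J$, if at all, in an initial segment of $J$. For $b\ge b_{m-q}$, the smallest maximizing interval does not meet $J$. Therefore

$$D_j(b)\le\tilde D(b)+O\,\mathbb 1\{b<b_{m-q}\}.$$

By (17), (18) and $\tilde W\ge\tilde\Gamma$, the point $j$ is $(C_L+2e^{2q-m}O^-)$-high in the new sequence. Given the steps in $J$, (15) bounds the probability of this by $C_LN^{-1}\exp(e^{2q-m}O^-)$.

Let $\Gamma^J(i)$ be defined like $\Gamma_{j'}(i)$, but using only subintervals of $J$. Put $\ell=m-3q$. Goodness of $j'$ implies the event

$$E'=\{\Gamma^J(i)\ge i\mu_N/U+\psi(i)-C_L\text{ for }i\le\ell\}.$$

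We always have $\Gamma^J(i)\le W_{j'}(i)$. So (14) and $|\psi(\ell)-\psi(m)|\le3q$ give

$$P(E')\le C_L(1+\psi(\ell))^3e^{-2\ell-\lambda\psi(\ell)}\le C_Le^{-2m-\lambda\psi(m)/2}.$$

The event $E'$ is increasing in the steps in $J$, whereas $O^-$ is decreasing in them. By Harris's inequality,

$$E\big(\mathbb 1_{E'}\exp(e^{2q-m}O^-)\big)\le P(E')\,E\exp(e^{2q-m}O^-)\le CP(E').$$

Combining these bounds proves the lemma. □

Let $\mathcal N_L$ be the number of $L$-good points in $[0,N]$. Summing Lemma B.3 over pairs, and using (15), gives

$$E\mathcal N_L^2\le C_L.\tag{19}$$

PROOF OF PROPOSITIONS 1(i), 1(ii) AND 2(i). The case $m=0$ of Lemma B.1 is Proposition 1(i).

Outside the exceptional event of that lemma, every $j\in[0,N]$ with $\Gamma_j\ge\mu_N-K$ is $(A+K)$-high. By Lemma B.2, for large $L$ and with probability close to one, all these points are $L$-good and satisfy $\Gamma_j\le\mu_N+L$. Their number is then tight, by (19).

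By Lemma B.3, the expected number of good pairs at a distance in $[N^{1/10},\delta N]$ is at most $C_L\sum e^{-\lambda\psi(m)/2}$. The sum is over $U/10-1\le m\le U+1-\frac12\log(1/\delta)$, and it tends to zero as $N\to\infty$ and then $\delta\to0$. This proves Proposition 1(ii).

Finally, let $j$ be good with $\Gamma_j\le\mu_N+L$. Then $Y_U\le C_L$ by (16), so

$$X_{j,r}\le Y_U-Y_{U-r}\le C_L.$$

For $1\le m\le U_1$, (12) gives $W_j(m)-vm\ge5\psi(m)-L-C-\frac92\log m\ge-C_L$. So $\mathcal F_j^A\cap\mathcal C_j^A$ holds once $A$ is large depending on $L$. Stationarity now gives Proposition 2(i). □

## APPENDIX C: THE FIRST MOMENT

We use the conditioned local limit theorem of Grama and Xiao ([16], Theorem 1.1), which holds for centered nonlattice steps with a moment of order greater than two. Let $T_i$ be a random walk with steps $-\zeta$ and step variance $\sigma_0^2$, and let $\varrho(u)=ue^{-u^2/2}\mathbb 1_{\{u\ge0\}}$. The theorem states that, for continuous $\chi\ge0$ of compact support,

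$$E\big(\chi(x+T_\ell-y);\ x+T_i\ge0\text{ for }i\le\ell\big)\sim\frac{2h(x)}{\sqrt{2\pi}\,\sigma_0^2\,\ell}\,\varrho\Big(\frac y{\sigma_0\sqrt\ell}\Big)\int\chi.\tag{20}$$

This holds uniformly for $x$ in compact subsets of $[0,\infty)$ and $y\in[\sqrt\ell/K,K\sqrt\ell]$, for each $K$. By Lemma A.2(a), applied to the two halves of the walk, the left side is at most $C_\chi(1+x)/\ell$ for every $y$.

PROOF OF PROPOSITION 2(ii). Let $\chi$ vanish outside $[-K_0,K_0]$, and let $T$ be as in the definition of $F$. By (12), the events $\mathcal F_j^A$, $\mathcal C_j^A$ and $\{Y_U\ge-K_0\}$ together imply that $j$ is $A'$-high, for some $A'$ depending on $A$ and $K_0$.

So $|J_N|$ is bounded by a constant times the number of $A'$-high points in $[-TN,TN]$. The number of $L$-good ones is bounded in $L^2$, by (19). The number of the others has small mean for large $L$, by Lemma B.2. This proves uniform integrability.

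*Step 1: Three replacements.* Fix $R$. First, replace $F_j=F(B_N,j/N)$ by its conditional expectation $F_j^R$, under $P$, given the outer part of level $U-R$ at $j$. Second, replace the height $Y_U-\Delta(U)$ by $Y_U-\Delta^R$, where $\Delta^R$ is the contribution to $\Delta(U)$ from the levels above $U-R$.

We claim that this changes $EJ_N$ by an amount that tends to zero as $N\to\infty$ and then $R\to\infty$. Only $A'$-high points contribute to either version. By Lemma B.2, it therefore suffices to treat $L$-good points, for fixed $L$.

For a good point, (9) and (16) give

$$\Delta(U)-\Delta^R\le C_LRe^{-R},\qquad|I_j(U-R)|\le C_LRe^{-2R}N.$$

The variable $F_j^R$ is the average of $F$ over paths in which the inner part is replaced by an independent copy. Suppose both inner parts have length at most $\delta N$, where $\delta\le1/2$, and the copy has oscillation at most $\delta'\sqrt N$. Then the two rescaled paths differ on $[-T,T]$ by at most $C(\delta'+\omega_N(2\delta))$. Here $\omega_N$ is the modulus of continuity of $B_N$ on a fixed compact interval.

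By (2) and the tightness of $B_N$, the rescaled length and oscillation of the copy tend to zero in probability in our double limit. So the maximum of $|F_j-F_j^R|$ over good points, which is bounded, tends to zero in $L^2$. The claim follows from (19) and the Cauchy–Schwarz inequality.

Third, replace the event that $j$ is a peak by

$$\mathcal P=\{j\text{ is a peak and }I_j(U_1)\supset[j-N^{1/10},j+N^{1/10}]\}.$$

This event is determined by the inner part of level $U_1$. Indeed, for $j'\in I_j(U_1)$ and $b\ge b_{U_1}$, extending an interval beyond $I_j(U_1)$ cannot increase $S(I)-b|I|$.

The inclusion in $\mathcal P$ holds if each side of $j$ has a face with $k>N^{1/10}$ and $s>b_{U_1}$. On each side, the $Q$-mean of the number of such faces is at least

$$\sum_{N^{1/10}<k\le b_{U_1}^{-2}}k^{-1}P(S_k>\sqrt k)\ge c\log N.$$

So the inclusion fails with $Q$-probability $O(N^{-c})$. Since $Y_U\ge-K_0$ on the terms considered, the change of measure shows that the third replacement costs $O(U^{3/2}N^{-c})$.

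*Step 2: Integrating out the middle levels.* Put $\chi_\lambda(x)=e^{-\lambda x}\chi(x)$ and $\Xi=W(U_1)-vU_1$. After the replacements, $N$ times the mean of the $j$th term equals

$$\beta_NU^{3/2}E_Q\Big(F_j^R\,e^{-\lambda\Delta^R}\chi_\lambda(Y_U-\Delta^R);\ \mathcal P\cap\mathcal F_j^A\cap\mathcal C_j^A\Big).\tag{21}$$

Here $\beta_N=NU^{-3/2}Ee^{\lambda(W(U)-\mu_N)}\asymp1$ by (10), and

$$Y_U=\Xi+X_{j,U_2}+\tfrac92\log U.$$

Condition on the inner part of level $U_1$ and on the outer part of level $U-R$. The remaining $\ell=U_2-R$ variables $\xi_m-v$ are independent of both. They may be replaced by independent copies of $\zeta$, at a cost of $Ce^{-cU}$ in total variation.

On $\{\max_{r\le R}X_{j,r}\le A\}$, both $x=A-X_{j,R}$ and $\Delta^R$ lie in $[0,A+vR]$. Apply (20) with this $x$, with the target function $u\mapsto\chi_\lambda(-u)$, and with

$$y=\Xi+\tfrac92\log U+A-\Delta^R=\Xi+O(\log U).$$

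By Lemma A.2(c) and the bound stated after (20), the values $\Xi\notin[\sqrt U/K,K\sqrt U]$ contribute at most $C_{A,R}/K$ to (21). Recall also that $Q(\mathcal F_j^A)\le C_AU^{-1/2}$. Letting $N\to\infty$ and then $K\to\infty$, we find that (21) equals

$$c_N^A\int\chi_\lambda\ \cdot\ E_Q\Big(F_j^R\,h(A-X_{j,R})\,e^{-\lambda\Delta^R};\ \max_{r\le R}X_{j,r}\le A\Big)+o(1),\tag{22}$$

uniformly in $j$, where

$$c_N^A=\frac{2\beta_NU^{3/2}}{\sqrt{2\pi}\,\sigma_0^2\,U_2}\,E_Q\Big(\varrho\Big(\frac\Xi{\sigma_0\sqrt{U_2}}\Big);\ \mathcal P\cap\mathcal F_j^A\Big).$$

These numbers are nondecreasing in $A$ and bounded by $C_A$. They do not depend on $F$, $\chi$ or $R$.

*Step 3: The Brownian limit.* The expectation in (22) involves only the outer part of level $U-R$. On that part, $Q$ has density proportional to $e^{\lambda(W(U)-W(U-R))}$. By (10), the normalizing constant tends to $e^{2(\sqrt3-1)R}$. Moreover

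$$W(U)-W(U-R)-\Delta^R=\sum_{b_U<s\le b_{U-R}}k(s-b_U)^2.$$

Let $z(w,t)$ be the density in (3), computed for the path $w$. It is bounded, and $z(B_N,j/N)$ is a function of the outer part. Hence the expectation in (22) equals

$$E\big(F(B_N,j/N)\,z(B_N,j/N)\big)+o(1).$$

The sums over faces that enter $z$ are continuous functions of the integrals $\int_1^{e^r}D_t(b)\,db$, the values $D_t(e^r)$ and the lengths of the maximizing intervals at $b=e^r$, for $0\le r\le R$. For Brownian motion, these maximizing intervals are a.s. unique. Donsker's theorem, (2) and the continuous mapping theorem therefore give joint convergence of $B_N$ and these sums.

By Lemma A.1, the limit $X_r(t)$ has no atom at $A$, and $h$ is continuous. Center the path at $j$, using stationarity, and sum over $j$. This gives

$$\frac1N\sum_jE\big(F(B_N,j/N)\,z(B_N,j/N)\big)\to E\int F(B,t)\,Z_R^A(dt),$$

which completes the proof. □

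PROOF OF PROPOSITION 1(iii). Take a continuous, nonzero $\chi$ with $0\le\chi\le\mathbb 1_{[0,1]}$. Repeat Step 2 with $R=0$, without the factor $F_j^R$ and without the event $\mathcal P$. For large $A$, the lower bound in Lemma A.2(c) and (20) give

$$N\,E\big(\chi(Y_U);\ \mathcal F_j^A\cap\mathcal C_j^A\big)\ge c.$$

The points counted here are $A'$-high. By Lemma B.2, it follows that $E\mathcal N_L\ge c/2$ for some $L$. Then (19) and the Cauchy–Schwarz inequality give $P(\mathcal N_L>0)\ge c'>0$. By (17), every $L$-good point has $\Gamma_j\ge\mu_N-C_L$. □
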